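# Three-dimensional steady water waves on monotone shear currents, with and without surface tension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth shear current of finite depth whose shear does not vanish carries smooth, doubly periodic, genuinely three-dimensional travelling waves. The vorticity is neither small nor parallel to the velocity, and the surface tension may be zero. To our knowledge these are the first three-dimensional waves bifurcating from a non-uniform unidirectional current, and the first doubly periodic pure gravity waves with vorticity.

## 1. Introduction

Fix $d,g>0$ and $\sigma\ge0$. The steady water wave problem is

$$
\begin{aligned}
&(u\cdot\nabla)u+\nabla p+ge_z=0,\quad \nabla\cdot u=0&&\text{for }-d<z<\eta(x,y),\\
&u\ \text{is tangent to the boundary}&&\text{at }z=-d\text{ and }z=\eta,\\
&p+\sigma\kappa=0&&\text{at }z=\eta,
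\end{aligned}\tag{1.1}
$$

where $\kappa=\nabla\cdot\big(\nabla\eta/\sqrt{1+|\nabla\eta|^2}\big)$. Every shear flow $u=U(z)e_x$, $\eta=0$ is a solution.

### Previous results

Irrotational doubly periodic waves exist for $\sigma>0$ [17, 5]. For $\sigma=0$ there are small divisors, which Iooss and Plotnikov overcame [12, 13].

With vorticity there are two existence theories, and both require $\sigma>0$.

* Lokharu, Seth and Wahlén [16] treated Beltrami flows, $\nabla\times u=\alpha u$. See [8] for another proof, and Hilder, To and Wahlén [11] for global continuation.
* Seth, Varholm and Wahlén [18] constructed symmetric waves with small vorticity near uniform flows.

For non-uniform flows $U(z)e_x$ the known results are negative. Constant nonzero vorticity excludes three-dimensional waves [20]. Seth, Varholm, Wahlén and Weber [19] showed that $C^2$ curves of symmetric waves bifurcating from a non-uniform, non-stagnant shear flow are two-dimensional to leading order. They left the asymmetric case open. The survey [10] lists both pure gravity waves with vorticity and bifurcation from non-uniform shear flows as open problems.

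The interior equations are also those of magnetohydrostatics. There Weitzner [21] found formal doubly periodic expansions. The recent non-symmetric equilibria of [7, 14] fill solid tori and do not involve the water wave boundary conditions.

### Results

Assume

$$U\in C^\infty[-d,0],\qquad U>0,\qquad U'<0,\qquad g\int_{-d}^0U^{-2}\,dz\ne1. \tag{1.2}$$

For $r\ge0$ let $\psi_r$ solve $(U^2\psi')'=r^2U^2\psi$ with $\psi(-d)=0$ and $\psi(0)=1$. For $k=(k_x,k_y)\neq0$ put

$$N(r)=U(0)^2\psi_r'(0)/r^2,\qquad \Delta(k)=k_x^2N(|k|)-g-\sigma|k|^2 .$$

The dispersion relation is $\Delta(k)=0$. Call $k$ *admissible* if

$$k_x>0,\qquad k_y\ne0,\qquad \Delta(k)=0,\qquad (U\psi_{|k|})'>0\ \text{ on }[-d,0].$$

Since $(U\psi_r)''=(r^2+U''/U)\,U\psi_r$, the last condition holds whenever $|k|^2\ge\max(-U''/U)$. For Couette flow it always holds. The admissible vectors form an analytic curve $\mathcal A$, which we equip with arc length.

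Fix $t_1,t_2\ne0$. Given linearly independent $k_1,k_2$, we seek $C^\infty$ solutions of (1.1) that are $2\pi$-periodic in two phases $\theta_j=k_j^\varepsilon\cdot(x,y)$ and satisfy

$$
\begin{gathered}
k_j^\varepsilon=k_j+(0,O(\varepsilon^2)),\qquad u=U(z)e_x+O(\varepsilon),\\
\eta=\varepsilon(t_1\cos\theta_1+t_2\cos\theta_2)+O(\varepsilon^2).
\end{gathered}\tag{1.3}
$$

The errors are measured in every $C^m$, with $U$ extended smoothly.

**Theorem 1.** *Assume (1.2). Almost every pair $(k_1,k_2)\in\mathcal A\times\mathcal A$ is linearly independent and has the following property.*

*(a) If $\sigma>0$, there is a continuous curve of solutions (1.3), $0\le\varepsilon\le\varepsilon_0$.*

*(b) If $\sigma=0$, let $k_j(\lambda)$ be the point of $\mathcal A$ near $k_j$ whose first component is $\lambda$ times that of $k_j$. There is an interval $I$ around $1$ such that for every $\iota>0$ there is $\varepsilon_0>0$ with the following property. For each $\varepsilon\in(0,\varepsilon_0]$, a solution (1.3) with $k_j(\lambda)$ in place of $k_j$ exists for all $\lambda\in I$ outside a set of measure less than $\iota$.*

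*In both cases $u\times(\nabla\times u)$ vanishes nowhere.*

**Corollary 2.** *Let $V\in C^\infty[-d,0]$ with $V'\ne0$ everywhere, and let $\sigma\ge0$. For every sufficiently large $|c|$ with $cV'>0$, there are genuinely three-dimensional doubly periodic waves of speed $c$ arbitrarily close to the current $V(z)e_x$.*

We do not treat non-monotone currents, critical layers, or waves running in the opposite direction.

### Method

We prescribe the same Diophantine rotation number on every Bernoulli surface. The linearised problem at the shear flow then loses derivatives, and its invertibility is not stable under general perturbations.

The key observation is that the wave itself creates a potential of order $\varepsilon^2$ with a favourable sign (Lemma 5). This gives an energy estimate. A Sobolev weight that is locally constant near the small divisors upgrades it to tame estimates. For $\sigma=0$ a second family of small divisors appears at the surface, and we handle it with a parametrix built mode by mode.

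Several ideas come from elsewhere.

* Our formulation is a hodograph version of the two-stream-function formulation used by Buffoni and Wahlén [3].
* The completed square in Lemma 4 is modelled on the energy principle of [2]. The potential plays the role of a magnetic well. For weak shear it is the product of the current shear and the Stokes drift shear, as in Craik–Leibovich theory [4, 15].
* The reparametrisation and successive averaging in §5.5 follow ideas of [12, 13, 1].
* Separation of small divisors is a classical tool [6], and the iteration is of Nash–Moser–Zehnder type [9, 22].

## 2. Choice of the lattice

We have $N(r)=\min\int U^2(r^{-2}\psi'^2+\psi^2)\,dz$, taken over $\psi$ with $\psi(-d)=0$ and $\psi(0)=1$. Hence

$$\min U^2\le r\tanh(rd)\,N(r)\le\max U^2,\qquad -2N\le rN'<0. \tag{2.1}$$

In particular $\partial_{k_y}\Delta\ne0$ on $\mathcal A$, so $\mathcal A$ is locally an analytic graph $k_y=l(k_x)$.

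*Proof of Corollary 2.* By reflection assume $V'>0$. Pass to the moving frame and replace $u$ by $-u$, so that $U=c-V$. For large $c$, (1.2) holds, $|U''/U|\le1$, and $N(1)>g+\sigma$. Then $\mathcal A$ contains a unit vector, hence an arc, and Theorem 1 applies. ∎

**Lemma 3.** *Write $k_j=(\omega^0_j,\ell^0_j)$. For almost every pair in $\mathcal A\times\mathcal A$:*

1. *$k_1,k_2$ are independent, and for some $c>0$ we have $|\omega^0\cdot n|\ge c|n|^{-2}$ for all $n\in\mathbb Z^2\setminus0$;*
2. *$\Delta(n_1k_1+n_2k_2)\ne0$ whenever $|n|>1$;*
3. *$l'-2l/k_x$ takes different values at $k_1$ and $k_2$.*

*Proof.* Let $\varphi(z,\xi)$ solve $(U^2\varphi_z)_z=\xi U^2\varphi$ with $\varphi=0$ and $\varphi_z=1$ at $z=-d$. The dispersion relation reads $k_x^2=\Omega(|k|^2)$, where

$$\Omega(\xi)=\frac{(g+\sigma\xi)\,\xi\,\varphi(0,\xi)}{U(0)^2\varphi_z(0,\xi)} .$$

This function is meromorphic on $\mathbb C$ and regular at $0$. By Sturm–Liouville theory it has infinitely many zeros.

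Suppose $l$ were a polynomial on an arc. Then $t^2=\Omega(t^2+l(t)^2)$ for all $t\in\mathbb C$. The polynomial $t^2+l(t)^2$ is onto, so $\Omega$ would have only one zero, a contradiction. Thus $l/k_x$, $l'$ and $l'-2l/k_x$ are nonconstant analytic functions on every arc. This gives (3) and independence. The Diophantine condition holds almost everywhere.

If $n_1n_2\ne0$, the map $(k_1,k_2)\mapsto n_1k_1+n_2k_2$ is a local diffeomorphism wherever the slopes $l'$ differ, hence almost everywhere. Since $\{\Delta=0\}$ is a null set, (2) follows for these $n$.

Finally, suppose $\Delta(nk)=0$ along an arc for an integer $|n|\ge2$. Then $\Omega(n^2\xi)=n^2\Omega(\xi)$ identically. Taylor expansion makes $\Omega$ linear, again a contradiction. ∎

Fix such a pair and write $k_j(\lambda)=(\lambda\omega_j^0,\ell^0_j(\lambda))$. If $\sigma>0$, put $I=\{1\}$. If $\sigma=0$, let $I$ be a sufficiently small compact interval around $1$. In particular, admissibility and property (2) for $|n|\le3$ hold throughout $I$.

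From now on $\omega=\lambda\omega^0$ with $\lambda\in I$, and $\ell\in\mathbb R^2$ is close to $\ell^0(\lambda)$. Periodic functions are functions of $\theta=\omega x+\ell y\in\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$. We write

$$\partial_x=\omega\cdot\partial_\theta,\quad \partial_y=\ell\cdot\partial_\theta,\quad e_n=e^{in\cdot\theta},\quad k(n)=(\omega\cdot n,\ell\cdot n).$$

The mean over $\mathbb T^2$ is denoted by $\operatorname{av}$. The operator $\partial_x^{-1}$ is defined to annihilate the mean, and it loses two derivatives.

## 3. Streamline coordinates

Let $\Phi(x,y,z)=(x,Y,Z)$ be a near-identity map on $-d\le z\le0$, and write $R=(Y,Z)$. We require that $Y-y$ is periodic and odd in $\theta$, that $Z$ is periodic and even, and that $Z=-d$ on the bed. The free surface is the image of $z=0$. Put

$$J=\det\Phi',\qquad M=\Phi'^T\Phi'/J,$$

and define the velocity and pressure at the point $\Phi$ by

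$$u=\frac{U(z)}J\,\Phi_x,\qquad p=\tfrac12U(z)^2-\tfrac12|u|^2-gZ .$$

By Piola's identity, $u$ is divergence free. It is also tangent to both boundaries.

The velocity one-form pulls back to $m=u\cdot d\Phi=UMe_x$. The Bernoulli function is $U^2/2$, so the Euler equation is $(U/J)\,i_{\partial_x}dm+UU'dz=0$. Thus (1.1) holds if

$$
\begin{aligned}
E_1&:=\partial_xm_2-\partial_ym_1=0,\\
E_2&:=\partial_xm_3-\partial_zm_1+U'J=0,\\
E_0&:=(p+\sigma\kappa)|_{z=0}=0 .
\end{aligned}
$$

Put $\mathbf E=(UE_1,UE_2,JE_0)$. Its components are odd, even and even. For a solution, $u\times(\nabla\times u)$ is the gradient of $U^2/2$, which never vanishes.

The linearisation will have the following form. For $\zeta=(v,w)$ put

$$
\begin{gathered}
D\zeta=(-v_y-w_z,\ v_x,\ w_x),\qquad F=D\zeta+\gamma w,\qquad \mu=AF,\\
L\zeta=(\partial_x\mu_2-\partial_y\mu_1,\ \ \partial_x\mu_3-\partial_z\mu_1-\gamma\cdot\mu-Ww),\\
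\mathcal L\zeta=\big(L\zeta,\ [-\mu_1-aw+\sigma\nabla\cdot(H\nabla w)]_{z=0}\big).
\end{gathered}\tag{3.1}
$$

Here $A$ and $H$ are real symmetric matrices, $\gamma$ is a real vector, $W$ and $a$ are real functions, and $\nabla=(\partial_x,\partial_y)$.

We write $\equiv$ for equality up to terms that are linear in $\mathbf E$ and its derivatives, and also linear in $\zeta$ and its derivatives when $\zeta$ occurs. The coefficients of such terms are smooth functions of finitely many derivatives of $R$. Traces on the bed are allowed.

**Lemma 4.** *Let $\chi=\partial_ym_3-\partial_zm_2$ and $\beta=(U'J,-\chi,\beta_3)$, where $\beta_3$ is any function. Set*

$$
\begin{gathered}
A=U^2M,\qquad \gamma=(M^{-1}\beta-U'e_x)/U,\\
W=U\partial_x\beta_3-UU'J_z+U'^2J-\beta\cdot M^{-1}\beta .
\end{gathered}\tag{3.2}
$$

*(i) The variation $\dot R=vR_y+wR_z$ gives $\dot{\mathbf E}\equiv\mathcal L\zeta$. Here $a,H$ are smooth functions of derivatives of $R$, equal to $g$ and the identity at the shear flow.*

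*(ii) If $\beta_3=-\chi Y_z/Y_y$ on the bed, then $\gamma_3=0$ and $W\equiv0$ there.*

*Proof.* Regard $\beta$ as a one-form and $\zeta$ as the vector field $v\partial_y+w\partial_z$. Directly from the definitions,

$$dm\equiv dz\wedge\beta,\qquad \chi_x+U'J_y=\partial_yE_2-\partial_zE_1\equiv0. \tag{3.3}$$

(i) We have $\dot\Phi=\zeta\cdot\nabla\Phi$. So $\dot J=(Jv)_y+(Jw)_z$, and $M$ changes by its Lie derivative along $\zeta$. The Lie derivative of the vector density $Ue_x$ is $-b$, where $b=UD\zeta-U'we_x$. The Leibniz rule gives

$$\dot m=\mathrm{Lie}_\zeta\, m+Mb,\qquad \big(\tfrac12|u|^2\big)^{\textstyle\cdot}=\zeta\cdot\nabla\tfrac12|u|^2+U(Mb)_1/J .$$

Since $Mb+\beta w=\mu/U$, Cartan's formula and (3.3) give $d\dot m\equiv d\big(\mu/U-(\beta_3w-\chi v)\,dz\big)$. This yields the first component of $L$, and

$$\dot E_2\equiv\partial_x(\mu_3/U)-\partial_z(\mu_1/U)-\partial_x(\beta_3w-\chi v)+U'\dot J .$$

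By (3.3), the last two terms are $\equiv-\beta\cdot D\zeta-(\partial_x\beta_3-U'J_z)w$. Also

$$U\beta\cdot D\zeta=\gamma\cdot\mu+(U'/U)\mu_1-(\beta\cdot M^{-1}\beta-U'^2J)w .$$

Together these give the second component of $L$.

At the surface, $U(Mb)_1=\mu_1-UU'Jw$, and the remaining terms of $\dot E_0$ that contain $v$ add up to $v\partial_yE_0\equiv0$. The variation of $\eta$ at a fixed physical point is $\dot\eta=Jw/Y_y$. The linearised curvature operator is symmetric and in divergence form. After changing variables and multiplying by $J$, it becomes $(J/Y_y)\nabla\cdot(\tilde H\nabla\dot\eta)$ with $\tilde H$ symmetric. This equals $\nabla\cdot(H\nabla w)$ plus a multiple of $w$, where $H=(J/Y_y)^2\tilde H$. Collecting all multiples of $w$ defines $a$.

(ii) Let $\beta^\sharp$ be the physical vector with $\beta^\sharp\cdot\partial_i\Phi=\beta_i$. Then

$$M^{-1}\beta=J\Phi'^{-1}\beta^\sharp,\qquad \beta\cdot M^{-1}\beta=J|\beta^\sharp|^2 .$$

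Put $q=Y_z/Y_y$ and $\partial_*=\partial_z-q\partial_y$. On the bed, $\partial_*\Phi$ is vertical and $\beta(\partial_*)=0$. So $\beta^\sharp$ is horizontal, and $\gamma_3=0$.

The vertical velocity vanishes on the bed. Hence, for $i=1,2$,

$$\partial_*u\cdot\partial_i\Phi=dm(\partial_*,\partial_i)\equiv\beta_i .$$

Therefore $|\beta^\sharp|^2\equiv\beta^\sharp\cdot\partial_*u$. The horizontal part of $\partial_*\Phi_x$ is $q_x\Phi_y$. Using $u=(U/J)\Phi_x$ and (3.3), we get

$$J|\beta^\sharp|^2\equiv U'^2J-UU'(J_z-qJ_y)-U\chi q_x\equiv U'^2J-UU'J_z-U(\chi q)_x .$$

Since $\beta_3=-\chi q$, this says $W\equiv0$. ∎

## 4. The approximate solution and the sign of the potential

At the shear flow, with $\beta_3=0$, we have $A=U^2\,\mathrm{Id}$, $\gamma=0$ and $W=0$. Call this operator $\mathcal L^0$. For $k=k(n)$ and $r=|k|$, define

$$\zeta^0[e_n]=(ik_y\psi_r'/r^2,\ \psi_r)\,e_n,$$

with first component $0$ if $n=0$, and extend linearly. Then

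$$\mathcal L^0\zeta^0[e_n]=(0,\Delta_ne_n), \tag{4.1}$$

where $\Delta_n=\Delta(k(n))$ for $n\ne0$, and $\Delta_0=(\int U^{-2})^{-1}-g\ne0$.

On each Fourier mode, eliminating $v$ reduces the interior equations to an inhomogeneous form of the equation for $\psi_r$. Its Dirichlet problem is uniquely solvable. So $\mathcal L^0$ is invertible on every mode with $\Delta_n\ne0$. (On the mode $n=0$, both $v$ and the first equation are absent by parity.)

Take $\ell=\ell^0(\lambda)$ and put $R_1=\zeta^0[t_1\cos\theta_1+t_2\cos\theta_2]$. The quadratic terms generated by $R_1$ contain no modes with $|n|=1$. We can therefore choose a trigonometric polynomial $R_2$ so that

$$R=(y,z)+\varepsilon R_1+\varepsilon^2R_2+\varepsilon^3\hat R,\qquad \ell=\ell^0(\lambda)+\varepsilon^2\hat\ell \tag{4.2}$$

gives $\mathbf E=O(\varepsilon^3)$. Then $\mathcal F=\varepsilon^{-3}\mathbf E$ is a nonlinear differential operator that is smooth in all its arguments, including at $\varepsilon=0$. At $\varepsilon=0$ it equals

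$$\mathcal L^0\hat R+\hat\ell_1g_1^0+\hat\ell_2g_2^0+(\text{a trigonometric polynomial of degree }3),$$

where $g_j^0=(\partial_{\ell_j}\mathcal L^0)R_1$. Differentiating (4.1) gives

$$g_j^0=\big(0,\ t_j\,\partial_{k_y}\Delta(k_j(\lambda))\cos\theta_j\big)+\mathcal L^0\zeta_j, \tag{4.3}$$

where $\zeta_j$ has $w=0$ on both boundaries. The coefficient of $\cos\theta_j$ is nonzero. Hence $\mathcal F|_{\varepsilon=0}$ has a zero $(\hat R_*,\hat\ell_*)$ depending smoothly on $\lambda$.

Our unknown is $X=(\hat R-\hat R_*,\hat\ell-\hat\ell_*)$. By construction $\mathcal F(0)=O(\varepsilon)$.

**Lemma 5.** *For $X$ in a bounded set of $C^4$ and small $\varepsilon$, the relation $\dot{\mathbf E}\equiv\mathcal L\zeta$ holds with coefficients that are smooth functions of $\varepsilon$, $\lambda$, and finitely many derivatives of $X$ and their traces. They equal the flat coefficients at $\varepsilon=0$, and*

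$$W\ge0,\qquad \gamma_3^2\le C_0W, \tag{P}$$

*with $C_0$ independent of $\varepsilon$.*

*Proof.* In Lemma 4 take

$$\beta_3=-\chi Y_z/Y_y-\varepsilon U'Z_{1x}+\varepsilon^2b_2,$$

with $b_2$ to be chosen. Write $J=1+\varepsilon J_1+\varepsilon^2J_2+O(\varepsilon^3)$. The first-order equations are

$$Y_{1xx}+J_{1y}=0,\qquad UZ_{1xx}+UJ_{1z}+2U'J_1=0. \tag{4.4}$$

With (3.3) they give $\chi=\varepsilon U'Y_{1x}+O(\varepsilon^2)$. So the last two components of $\beta^\sharp$ are $-\varepsilon U'R_{1x}+O(\varepsilon^2)$. Since $\beta^\sharp\cdot\Phi_x=U'J$, its first component is $U'J+\varepsilon^2U'|R_{1x}|^2+O(\varepsilon^3)$. Therefore

$$W=U\partial_x\beta_3-UU'J_z+U'^2(J-J^3)-3\varepsilon^2U'^2|R_{1x}|^2+O(\varepsilon^3).$$

The coefficient of $\varepsilon$ vanishes by (4.4). Put $e=\operatorname{av}(|R_{1x}|^2+J_1^2)$ and $\bar J=\operatorname{av}J_2$. The mean of the coefficient of $\varepsilon^2$ is

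$$W_2=-U'(U\bar J'+2U'\bar J)-3U'^2e .$$

Now $m_1=U(1+|R_x|^2)/J$, so the mean of $E_2$ at order $\varepsilon^2$ gives $U\bar J'+2U'\bar J=(Ue)'$. Thus $W_2=-U'U^{-3}(U^4e)'$.

Write $r_j=|k_j(\lambda)|$ and $\psi_j=\psi_{r_j}$. The formula for $R_1$ gives

$$e=\tfrac12\sum_jt_j^2\omega_j^2\big(\psi_j^2+\psi_j'^2/r_j^2\big).$$

Using $(U^2\psi_j')'=r_j^2U^2\psi_j$, we obtain

$$\boxed{\,W_2=-2U'\sum_{j=1}^2t_j^2\omega_j^2\,\psi_j\,(U\psi_j)'\,}$$

By (1.2) and admissibility, $W_2\ge c(z+d)$ with $c>0$.

Let $\widetilde W_2$ be the full coefficient of $\varepsilon^2$ when $b_2=0$. It does not depend on $X$. It vanishes on the bed by Lemma 4(ii), because $\mathbf E=O(\varepsilon^3)$. Choose $b_2=-U^{-1}\partial_x^{-1}\widetilde W_2$. Then Lemma 4(ii) still applies, and $W=\varepsilon^2W_2+O(\varepsilon^3)$ in $C^1$.

Finally replace $W$ by $W-W|_{z=-d}$. By Lemma 4(ii) this preserves $\dot{\mathbf E}\equiv\mathcal L\zeta$. Now $W\ge(c\varepsilon^2-C\varepsilon^3)(z+d)$ and $|\gamma_3|\le C\varepsilon(z+d)$, which gives (P). ∎

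The function $\beta_3$ is odd, so $\mathcal L$ respects the parities of §3.

## 5. Linear theory

In this section the coefficients in (3.1) are arbitrary smooth ones satisfying (P). The unknowns may be complex, and no parity is imposed.

### 5.1 Norms and statement

Let $|\cdot|_s$ be the norm of $H^s(\mathbb T^2)$ or of $L^2_zH^s_\theta$, and let $(\cdot,\cdot)$ be the $L^2$ inner product.

Let $\|\cdot\|_s$ be the restriction norm on the slab of the Sobolev space on $\mathbb T^2\times\mathbb R$ with weight $(\langle n\rangle+|n_z|^{1/7})^s$. One $z$-derivative thus counts as seven $\theta$-derivatives:

$$\|f\|_s\simeq|f|_s+|\partial_z^{s/7}f|_0\qquad(s\in7\mathbb N).$$

On the boundary, $\|\cdot\|_s=|\cdot|_s$. Extension in $z$ and Fourier cutoffs give the usual interpolation inequalities and smoothing operators. We use the standard tame estimates for products, smooth nonlinear functions, traces and diffeomorphisms of $\mathbb T^2$, allowing a fixed loss of derivatives (see [9]).

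Put

$$\mathbf c=(A-U^2\mathrm{Id},\ \gamma,\ W,\ a-g,\ H-\mathrm{Id},\ \ell-\ell^0(\lambda)),\qquad \Gamma_s=1+\|\mathbf c\|_{s+s_0}.$$

We assume $\|\mathbf c\|_{s_0}\le\delta$ with $\delta$ small. The absolute constant $s_0$ may be increased finitely many times. Constants in $\lesssim$ may depend on $s$.

Let $\mathcal X$ be the space of smooth $\zeta$ with $w|_{z=-d}=0$ and $\operatorname{av}v=0$. Let $\mathcal Y$ be the space of smooth data $(G_1,G_2,G_0)$ with $\operatorname{av}G_1=0$. Let $\Pi$ be the projection onto the modes $|n|=1$. Define $\mathcal L_\Pi$ by adding $\Pi w|_{z=0}$ to the boundary component of $\mathcal L$.

For $\sigma=0$, let $\mathcal R_K$ be the set of $n$ with $|n|\ge K$ and

$$g/2\le k_x^2N(|k|)\le2g\quad\text{for }k=n_1k_1+n_2k_2 .$$

For large $K$, the vectors $k=k(n)$ with $n\in\mathcal R_K$ satisfy $k_x^2\simeq|k_y|\simeq|n|$.

**Proposition 6.** *(a) If $\sigma>0$ and $\delta$ is small, then $\mathcal L_\Pi:\mathcal X\to\mathcal Y$ is bijective, and*

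$$\|\mathcal L_\Pi^{-1}G\|_s\lesssim\|G\|_{s+s_0}+\Gamma_s\|G\|_{s_0}. \tag{5.1}$$

*(b) If $\sigma=0$, there are numbers*

$$d_n=\nu(\mathbf c)\frac{k_x^2}{|k_y|}-1+\frac{\tilde d_n(\mathbf c,\lambda)}{k_x},\qquad k=k(n),\quad n\in\mathcal R_K, \tag{5.2}$$

*with the following properties. The function $\nu$ is real and $\nu(0)=U(0)^2/g$. Both $\nu$ and $\tilde d_n$ are bounded and Lipschitz in $\lambda$ and in $\mathbf c$ (for the norm $\|\cdot\|_{s_0}$), uniformly in $n$.*

*Let $K$ be large. Let $I'\subset I$ be a compact set on which $\Delta(n_1k_1(\lambda)+n_2k_2(\lambda))\neq0$ for $1<|n|<K$. If $\delta$ is small, depending on $K$ and $I'$, then the conclusion of (a) holds whenever $\lambda\in I'$ and*

$$|d_n|\ge|n|^{-3}\quad\text{for all }n\in\mathcal R_K. \tag{5.3}$$

### 5.2 A weight adapted to the small divisors

Let $\Theta$ be the Fourier multiplier with $\Theta(n)=\max(1,|\omega^0\cdot n|^{-1})$ and $\Theta(0)=1$. Then $1\le\Theta(n)\lesssim\langle n\rangle^2$.

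Given functions $c_n(\theta)$, define $\mathrm{Op}(c)e_n=c_ne_n$ and $|||c|||_s=\sup_n\|c_n\|_{C^s}$. Multiplication operators are a special case. By Young's inequality, the norm of $\mathrm{Op}(c)$ on $L^2$ is $\lesssim|||c|||_3$.

**Lemma 7.** *There is a weight $\langle n\rangle_*\simeq\langle n\rangle$ such that, for $s\ge1$, the multiplier $P=\langle n\rangle_*^s$ satisfies*

$$\big|\Theta[P,\mathrm{Op}(c)]\Theta f\big|_0\lesssim|||c|||_{s_0}|f|_{s-1/2}+|||c|||_{s+s_0}|f|_0 .$$

*Proof.* Call $n$ *slow* if $|n|\ge n_0$ and $\Theta(n)>|n|^{1/8}$. Distinct slow sites with $|n|\le|n'|$ satisfy

$$c|n-n'|^{-2}\le|\omega^0\cdot(n-n')|\le2|n|^{-1/8},$$

so $|n-n'|\gtrsim|n|^{1/16}$. For large $n_0$, the balls of radius $|n|^{1/32}$ about the slow sites $n$ are therefore disjoint. On each such ball let $\langle\cdot\rangle_*$ be the constant $\langle n\rangle$. Elsewhere let it equal $\langle\cdot\rangle$.

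We claim that, for an absolute constant $s_*$,

$$\Theta(n)\Theta(n')\,\big|\langle n\rangle_*-\langle n'\rangle_*\big|\lesssim\langle n-n'\rangle^{s_*}\langle n'\rangle^{1/2}.$$

If neither site is slow, this follows from $\Theta\lesssim\langle\cdot\rangle^{1/8}$ and $|\langle\cdot\rangle_*-\langle\cdot\rangle|\lesssim\langle\cdot\rangle^{1/32}$. If one site is slow and the left side is nonzero, the other site lies outside its ball. Then $\langle n\rangle+\langle n'\rangle\lesssim\langle n-n'\rangle^{32}$, and the claim follows again.

The matrix entries of $\Theta[P,\mathrm{Op}(c)]\Theta$ are thus

$$\lesssim|\hat c_{n'}(n-n')|\,\langle n-n'\rangle^{s_*}\big(\langle n'\rangle^{s-1/2}+\langle n-n'\rangle^{s-1/2}\big).$$

Young's inequality completes the proof. ∎

From now on $|f|_s=|Pf|_0$. Either factor $\Theta$ in Lemma 7 may be dropped.

### 5.3 The Dirichlet problem

Define the Hermitian form $Q(\zeta,\tilde\zeta)=(AF,\tilde F)+(Ww,\tilde w)$, with norm $\|\cdot\|_Q$. For $\tilde\zeta\in\mathcal X$, integration by parts gives

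$$(L\zeta,\tilde\zeta)=-Q(\zeta,\tilde\zeta)-(\mu_1,\tilde w)_{z=0}. \tag{5.4}$$

Put $[\zeta]_s=|F|_s+|\Theta^{-1}w|_s$. We first show that on $\mathcal X$

$$[\zeta]_0+|\zeta|_{-4}\lesssim\|\zeta\|_Q. \tag{5.5}$$

Since $w_x=F_3-\gamma_3w$, condition (P) gives $|F|_0+|w_x|_0\lesssim\|\zeta\|_Q$. This controls the nonzero modes of $\Theta^{-1}w$. Next, $\partial_z\operatorname{av}w=\operatorname{av}(\gamma_1w-F_1)$ gives $|\operatorname{av}w|_0\lesssim|F|_0+\delta|w|_{-2}$, and the last term can be absorbed. Finally $v=\partial_x^{-1}(F_2-\gamma_2w)$. This proves (5.5).

Since $F(P\zeta)=PF-[P,\gamma]w$, we have

$$
\begin{aligned}
Q(\zeta,P\tilde\zeta)-Q(P\zeta,\tilde\zeta)={}&\big([P,A]F+A[P,\gamma]w,\ \tilde F\big)\\
&+\big([P,\gamma]\cdot AF+[P,W]w,\ \tilde w\big).
\end{aligned}
$$

Put $r_s=[\zeta]_{s-1/2}+\Gamma_s[\zeta]_0$. For $s\ge1$, Lemma 7 and (5.5) give

$$|Q(\zeta,P\tilde\zeta)-Q(P\zeta,\tilde\zeta)|\lesssim r_s\|\tilde\zeta\|_Q,\qquad [\zeta]_s\lesssim\|P\zeta\|_Q+r_s. \tag{5.6}$$

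For boundary functions $f=\sum f_ne_n$ put

$$|f|^\pm_s=|\varpi^{\pm1/2}f|_s,\qquad \varpi(n)=1+k_x^2/\langle n\rangle+\sigma|k|^2,\quad k=k(n).$$

Let $\zeta^0[f]=(v^0,w^0)$ be the flat extension of §4, for the current values of $\omega$ and $\ell$. By (2.1),

$$|D\zeta^0[f]|_0^2+|w^0|_0^2\lesssim\sum_n\frac{1+k_x^2}{\langle n\rangle}|f_n|^2\le(|f|_0^+)^2. \tag{5.7}$$

**Lemma 8.** *For smooth $f$ and $G=(G_1,G_2)$ with $\operatorname{av}G_1=0$, there is a unique $\zeta\in\mathcal X$ with $L\zeta=G$ and $w|_{z=0}=f$. For $s=0$ and $s\ge1$,*

$$[\zeta]_s\lesssim|f|_s^++|G|_{s+4}+\Gamma_s(|f|_0^++|G|_4), \tag{5.8}$$

$$\|\zeta\|_s\lesssim\|(G,f)\|_{s+s_0}+\Gamma_s\|(G,f)\|_{s_0}. \tag{5.9}$$

*If $f=0$, then also*

$$\big|\mu_1|_{z=0}\big|_s\lesssim|G|_{s+6}+\Gamma_s|G|_4. \tag{5.10}$$

*Proof.* Uniqueness follows from (5.4) and (5.5).

*Existence and horizontal derivatives.* Write $\zeta=\zeta^0[f]+\zeta'$. First take $\zeta'$ in the space of trigonometric polynomials of a fixed degree, with $v'\in L^2_z$ of mean zero and $w'\in H^1_0(-d,0)$. By (5.5), $Q$ is coercive on this space. So we can solve $Q(\zeta,\tilde\zeta)=-(G,\tilde\zeta)$ for all $\tilde\zeta$ in it.

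Testing with $\zeta'$ gives (5.8) for $s=0$. Testing with $P^2\zeta'$ and using (5.5)–(5.7) gives

$$\|P\zeta'\|_Q\lesssim|f|_s^++|G|_{s+4}+r_s .$$

Now use (5.6), and absorb $[\zeta]_{s-1/2}$ by interpolation. This proves (5.8) uniformly in the degree. A weak limit solves the problem and satisfies (5.8).

The equation

$$\partial_z\mu_1=\partial_x\mu_3-\gamma\cdot\mu-Ww-G_2 \tag{5.11}$$

and the trace inequality in $z$ give (5.10).

*Vertical derivatives.* Since $A$ is positive definite, $\mu=AF$ can be solved for $(F_1,F_2,\mu_3)$ in terms of $(\mu_1,\mu_2,F_3)$. The coefficient of $\mu_2$ in $F_2$ is then positive. Moreover,

$$
\begin{gathered}
F_3=w_x+\gamma_3w,\qquad \mu_2=\partial_x^{-1}(\partial_y\mu_1+G_1)+\operatorname{av}\mu_2,\\
v=\partial_x^{-1}(F_2-\gamma_2w),\qquad w_z=-F_1-v_y+\gamma_1w,
\end{gathered}
$$

and $\operatorname{av}\mu_2$ is determined by $\operatorname{av}(F_2-\gamma_2w)=0$.

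Put $\mathbf y=(w,\mu_1)$. These formulas and (5.11) express $v$ and $\partial_z\mathbf y$ in terms of $\mathbf y$ and $G$, with a loss of at most six $\theta$-derivatives and no $z$-derivative. By induction $\zeta$ is smooth. For $s=7,14,\dots$ we get

$$\|\mathbf y\|_s\lesssim|\mathbf y|_s+\|\partial_z\mathbf y\|_{s-7}\lesssim|\mathbf y|_s+\|\mathbf y\|_{s-1}+\|G\|_s+\Gamma_s(|\mathbf y|_7+|G|_7).$$

Interpolation and (5.8) give (5.9). ∎

### 5.4 The boundary operator and the case $\sigma>0$

Let $\zeta_f$ be the solution in Lemma 8 with $G=0$, and put $\Lambda f=-\mu_1|_{z=0}$. By (5.4), $(\Lambda f,\tilde f)=Q(\zeta_f,\tilde\zeta)$ for every $\tilde\zeta\in\mathcal X$ with $\tilde w|_{z=0}=\tilde f$. So $\Lambda$ is symmetric, and $(\Lambda f,f)$ is the minimum of $Q$ for the boundary value $f$.

By Lemma 8, inverting $\mathcal L_\Pi$ reduces to inverting the symmetric operator

$$\mathcal B=\Lambda-a+\sigma\nabla\cdot H\nabla+\Pi$$

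on $C^\infty(\mathbb T^2)$. It suffices to find a tame right inverse, because symmetry then gives injectivity. The flat operator $\mathcal B^0$ has symbol $\Delta_n+1_{|n|=1}$.

Call an operator $S$ *$\rho$-small* from the scale $|\cdot|^\pm$ to the scale $|\cdot|^-$ if $|Sf|_0^-\le\rho|f|_0^\pm$ and

$$|Sf|^-_s\le\rho|f|^\pm_s+C_s\big(|f|^\pm_{s-1/2}+\Gamma_s|f|^\pm_0\big)\qquad(s\ge2).$$

Suppose $S$ is $\frac12$-small on the scale $|\cdot|^-$. By interpolation, $|Sf|_s^-\le\frac34|f|_s^-+C_s\Gamma_s|f|_0^-$. Hence

$$|S^jf|_s^-\le(\tfrac34)^j|f|_s^-+C_s\,j(\tfrac34)^{j-1}\Gamma_s|f|_0^- .$$

So the Neumann series gives a tame inverse of $\mathrm{Id}+S$.

**Lemma 9.** *Given $\rho>0$, if $\delta$ is small then $\mathcal B-\mathcal B^0$ is $\rho$-small from $|\cdot|^+$ to $|\cdot|^-$.*

*Proof.* For the terms containing $a-g$ and $H-\mathrm{Id}$ this follows from Lemma 7. Next,

$$([P,\Lambda]f,\tilde f)=Q(\zeta_f,P\zeta_{\tilde f})-Q(P\zeta_f,\zeta_{\tilde f}).$$

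By (5.6)–(5.8), $|[P,\Lambda]f|_0^-\lesssim|f|^+_{s-1/2}+\Gamma_s|f|_0^+$. By symmetry, it remains to prove

$$|((\Lambda-\Lambda^0)f,f)|=o(1)\,(|f|_0^+)^2\qquad(\delta\to0).$$

Write $\zeta_f=\zeta^0[f]+\zeta'$. Then

$$(\Lambda f,f)=\|\zeta^0[f]\|_Q^2-\|\zeta'\|_Q^2,\qquad \|\zeta'\|_Q^2=-Q(\zeta^0[f],\zeta').$$

By (5.7), $\|\zeta^0[f]\|_Q^2=(\Lambda^0f,f)+O(\delta)(|f|_0^+)^2$.

To estimate $\zeta'$, split $f=f_{\mathrm I}+f_{\mathrm{II}}$, where $f_{\mathrm I}$ contains the modes with $|n|>K'$ and $|k_x|\le|n|^{1/4}$. By (5.7), $\|\zeta^0[f_{\mathrm I}]\|_Q\lesssim K'^{-1/4}|f|_0^+$.

For $\zeta^0=\zeta^0[f_{\mathrm{II}}]$ put $\mu^0=U^2D\zeta^0$. The flat equation gives $(\mu^0,D\zeta')=0$. Hence

$$Q(\zeta^0,\zeta')=\big(AF(\zeta^0)-\mu^0,\ F(\zeta')\big)+\big(Ww^0+\gamma\cdot\mu^0,\ w'\big).$$

The first term is $O(\delta)|f|_0^+\|\zeta'\|_Q$.

If $n'$ is a mode of $f_{\mathrm{II}}$, then $\Theta(n)\le C_{K'}\langle n-n'\rangle^8$ for all $n$. This is clear if $|n'|\le K'$ or $\Theta(n)=1$. Otherwise $|\omega\cdot(n-n')|\ge|n'|^{1/4}-\lambda$, so $\langle n\rangle\lesssim\langle n-n'\rangle^4$. It follows that

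$$|\Theta(Ww^0+\gamma\cdot\mu^0)|_0\le C_{K'}\delta|f|_0^+ .$$

By (5.5), $\|\zeta'\|_Q\lesssim(K'^{-1/4}+C_{K'}\delta)|f|_0^+$. Choose $K'$ large and then $\delta$ small. ∎

*Proof of Proposition 6(a).* For large $|n|$, (2.1) gives $\Delta_n\le-\sigma|k|^2/2$. With Lemma 3(2), this shows that the symbol of $\mathcal B^0$ has modulus at least $c\varpi(n)$ for all $n$. Hence $\mathcal B(\mathcal B^0)^{-1}-\mathrm{Id}$ is $\frac12$-small when $\delta$ is small. ∎

### 5.5 Pure gravity: proof of Proposition 6(b)

Put $B=A^{-1}$, and let the index $\perp$ denote the components $2,3$. Set

$$C=B_{\perp\perp}|_{z=0},\qquad \alpha=(\det C)^{-1/2}.$$

**Step 1: making $\alpha/a$ constant.** Define

$$\nu=\big(\operatorname{av}\sqrt{a/\alpha}\big)^{-2},\qquad b=\partial_x^{-1}\sqrt{\nu a/\alpha},$$

so that $1+b_x=\sqrt{\nu a/\alpha}$. Change variables by $x'=x+b$, that is, $\theta'=\theta+\omega b(\theta)$. Treat $v,w$ as scalars. Then $d\theta'=(1+b_x)\,d\theta$ and $D\zeta=\mathsf TD'\zeta$, where

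$$\mathsf T=\begin{pmatrix}1&-b_y&0\\0&1+b_x&0\\0&0&1+b_x\end{pmatrix}.$$

The forms $Q$ and $(aw,w)$ keep their structure, with

$$A'=\frac{\mathsf T^TA\mathsf T}{1+b_x},\quad \gamma'=\mathsf T^{-1}\gamma,\quad W'=\frac W{1+b_x},\quad a'=\frac a{1+b_x}.$$

The normalisation of $v$ plays no role, since adding a function of $z$ to $v$ does not change $Q$. Condition (P) persists with $2C_0$. Also $C'=C/(1+b_x)$, so $\alpha'/a'=\nu$.

Let $\mathcal C$ be the composition operator. It is tame, as are its adjoint and inverse, and

$$\mathcal C^*\mathcal B\mathcal C=\Lambda'-a'+\mathcal C^*\Pi\mathcal C .$$

The finite-rank operator $\mathcal C^*\Pi\mathcal C-\Pi$ is $O(\delta)$-small, so Lemma 9 remains valid for this operator. We now call it $\mathcal B$ and drop the primes.

**Step 2: boundary layers.** For $n\in\mathcal R_K$ put

$$h=1/k_x,\qquad \varkappa=k_y/k_x^2,\qquad \xi=z/h^2 .$$

Then $h^2\simeq|n|^{-1}$, and $\varkappa$ lies in a compact subset of $\mathbb R\setminus0$. Write

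$$\zeta=e_n\hat\zeta,\quad \mu_1=e_n\hat p,\quad \mu_\perp=h^{-1}e_n\hat\mu,\quad \mathsf d=i+h\partial_x,\quad \nabla_h=(i\varkappa+h^2\partial_y,\ \partial_\xi).$$

The equations $F=B\mu$ and $L\zeta=0$ become

$$
\begin{aligned}
\nabla_h\cdot\hat\zeta&=-hB_{1\perp}\hat\mu+h^2(\gamma_1\hat w-B_{11}\hat p),\\
\mathsf d\hat\zeta-B_{\perp\perp}\hat\mu&=h(B_{\perp1}\hat p-\gamma_\perp\hat w),\\
\mathsf d\hat\mu-\nabla_h\hat p&=\big(0,\ h\gamma_\perp\cdot\hat\mu+h^2(\gamma_1\hat p+W\hat w)\big).
\end{aligned}
$$

Expand the coefficients in powers of $z=h^2\xi$. We solve in powers of $h$, with boundary value $\hat w|_{\xi=0}=\phi(\theta)$.

At order zero, $\hat\zeta=-C\nabla_0\hat p$ and $\nabla_0\cdot C\nabla_0\hat p=0$. The solution that decays as $\xi\to-\infty$ is

$$\hat p=-\frac{\alpha\phi}{|\varkappa|}e^{\varsigma\xi},\qquad \varsigma(\theta)=\frac{|\varkappa|\sqrt{\det C}-i\varkappa C_{23}}{C_{33}},\qquad \operatorname{Re}\varsigma\ge c>0 .$$

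At each higher order the same elimination gives $\nabla_0\cdot C\nabla_0\hat p=(\text{polynomial in }\xi)\,e^{\varsigma\xi}$. This equation has constant coefficients in $\xi$, and $\varsigma$ is a simple characteristic root. So it has a solution of the same form, unique up to a multiple of $e^{\varsigma\xi}$. The condition $\hat w|_{\xi=0}=0$ at that order fixes the multiple.

We obtain a formal series $-\hat p|_{\xi=0}=\sum h^j\Lambda_j\phi$. The $\Lambda_j$ are differential operators whose coefficients are smooth functions of $\varkappa$, $\lambda$ and finitely many derivatives of $\mathbf c$. The first two are

$$\Lambda_0=\frac{\nu a}{|\varkappa|},\qquad \Lambda_1=a\Big(-\frac{2i\nu}{|\varkappa|}\partial_x+c_1\Big),\qquad c_1=O(\delta).$$

To check the second formula, note that at order $h$ a derivative of $\phi$ enters only through $\mathsf d$. Its coefficient is therefore found by treating $\mathsf d$ as a scalar in the leading system. That gives $-\hat p=-\mathsf d^2\alpha\hat w/|\varkappa|$. All other terms of order $h$ vanish when $\mathbf c=0$.

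**Step 3: approximate eigenfunctions.** We solve

$$\Big(\sum h^j\Lambda_j-a\Big)\phi=d\,a\,\phi$$

with $\phi=\sum h^j\phi^{(j)}$ and constants $d=\sum h^jd^{(j)}$. Orders zero and one are satisfied by

$$d^{(0)}=\frac\nu{|\varkappa|}-1,\qquad d^{(1)}=\operatorname{av}c_1,\qquad \phi^{(0)}=\exp\Big(\frac{|\varkappa|}{2i\nu}\partial_x^{-1}c_1\Big).$$

At order $j+1$ the equation reads

$$-\frac{2i\nu}{|\varkappa|}\,\partial_x\big(\phi^{(j)}/\phi^{(0)}\big)=d^{(j+1)}+\text{known terms}.$$

We choose $d^{(j+1)}$ to cancel the mean and apply $\partial_x^{-1}$.

Truncate all series at a fixed large order, and call the results $\phi_n$ and $d_n$. Multiply the boundary layer by a cutoff in $z$ that equals $1$ near the surface and $0$ near the bed. This gives $\zeta_n$ with surface value $w=\phi_ne_n$ and

$$L\zeta_n=e_nG_n,\qquad (-\mu_1-aw)|_{z=0}=e_n(d_na\phi_n+G_{0,n}).$$

Polynomials in $\xi$ times $e^{\varsigma\xi}$ are bounded for $\xi\le0$. Taylor's theorem and the tame estimates for nonlinear functions therefore give, if the truncation order is large enough,

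$$\sup_z\|G_n\|_{C^s(\mathbb T^2)}+\|G_{0,n}\|_{C^s}\lesssim\Gamma_s|n|^{-10},\qquad \|\phi_n\|_{C^s}\lesssim\Gamma_s. \tag{5.12}$$

Also $\|\phi_n-1\|_{C^3}\lesssim\delta+K^{-1/2}$.

The numbers $d_n$ have the form (5.2). They are obtained from $\mathbf c$ by the change of variables in Step 1 and by finitely many derivatives, smooth functions, means and applications of $\partial_x^{-1}$. This gives the stated Lipschitz bounds.

**Step 4: the parametrix.** Define

$$Te_n=(\mathcal B^0)^{-1}e_n\quad(n\notin\mathcal R_K),\qquad Te_n=\frac{\phi_ne_n}{g\,d_n}\quad(n\in\mathcal R_K).$$

By (2.1), a small change of $(\omega,\ell)$ of the kind we allow multiplies $k_x^2N(|k|)$ by a factor close to $1$, uniformly in $n$. So $|\Delta_n|\gtrsim\varpi(n)$ for $n\notin\mathcal R_K$ with $|n|\ge K$. The choice of $I'$ handles $|n|<K$. Thus the symbol of $\mathcal B^0$ has modulus at least $c(K,I')\varpi(n)$ outside $\mathcal R_K$. By (5.3) and (5.12), $T$ is tame.

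Write $\mathcal BT=\mathrm{Id}+S_1+S_2+S_3$, with the three terms as follows. Note that $\varpi\ge1$ everywhere and $\varpi\simeq1$ on $\mathcal R_K$.

* $S_1=(\mathcal B-\mathcal B^0)T$ acts on the modes outside $\mathcal R_K$. By Lemma 9, it is as small as we wish when $\delta$ is small.
* $S_2=\mathrm{Op}(a\phi_n/g-1)$ acts on the modes in $\mathcal R_K$. By Lemma 7, it is $O(\delta+K^{-1/2})$-small.
* $S_3$ also acts on the modes in $\mathcal R_K$. It consists of $\mathrm{Op}(G_{0,n}/gd_n)f$, of $\mathcal C^*\Pi\mathcal CTf$, and of the trace of $\mu_1$ for the Dirichlet problem with source $\mathrm{Op}(G_n/gd_n)f$ and zero boundary value.

In $S_3$, division by $d_n$ loses three derivatives and (5.10) loses six, while (5.12) gains ten. For the finite-rank term, integrating by parts ten times gives the same gain. Hence

$$|S_3f|_s\lesssim|f|_{s-1}+\Gamma_s|f|_{-1}$$

for $f$ with modes in $\mathcal R_K$. So $S_3$ is $O(K^{-1})$-small.

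Choose $K$ large and then $\delta$ small. The sum $S_1+S_2+S_3$ is then $\frac12$-small, and $\mathcal B$ has a tame right inverse. ∎

## 6. Proof of Theorem 1

If $\sigma>0$, put $I'=\{1\}$. If $\sigma=0$, fix a large $K$. Each function $\lambda\mapsto\Delta(n_1k_1(\lambda)+n_2k_2(\lambda))$ with $1<|n|<K$ is analytic and nonzero at $1$. So we can choose $I'$ as in Proposition 6, with $|I\setminus I'|<\iota/3$.

We work with families depending on $(\varepsilon/\varepsilon_0,\lambda)$ in compact subsets of $[0,1]\times I'$. In this section $\|\cdot\|_s$ denotes the supremum of the previous norm plus the Lipschitz constant with respect to these parameters.

Estimate (5.1) holds for these norms, with a larger $s_0$, by the identity

$$\mathcal L_\Pi^{-1}-\tilde{\mathcal L}_\Pi^{-1}=\mathcal L_\Pi^{-1}(\tilde{\mathcal L}_\Pi-\mathcal L_\Pi)\tilde{\mathcal L}_\Pi^{-1}.$$

We have $\|\mathcal F(0)\|_0\lesssim\varepsilon_0$. Let $s_1$ be a large fixed number and suppose $\|X\|_{s_1}\le1$. By Lemma 5, (P) holds and

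$$\|\mathbf c\|_s\lesssim\varepsilon_0(1+\|X\|_{s+s_0}).$$

So Proposition 6 applies when $\varepsilon_0$ is small, provided (5.3) holds if $\sigma=0$. By uniqueness, $\mathcal L_\Pi^{-1}$ preserves reality and parity.

### The Newton step

For $\dot X=(vR_y+wR_z,\dot\ell)$ we have

$$\mathcal F'(X)\dot X\equiv\mathcal L\zeta+\dot\ell_1g_1+\dot\ell_2g_2,\qquad g_j=g_j^0+O(\varepsilon).$$

Take

$$\zeta=-\mathcal L_\Pi^{-1}\big(\mathcal F(X)+\dot\ell_1g_1+\dot\ell_2g_2\big),$$

and choose $\dot\ell$ so that $\Pi w|_{z=0}=0$. This is a uniformly invertible $2\times2$ system. Indeed, by (4.3) and (5.1), the surface value of the second component of $\mathcal L_\Pi^{-1}g_j$ is

$$t_j\,\partial_{k_y}\Delta(k_j(\lambda))\cos\theta_j+O(\varepsilon).$$

With this choice $\mathcal L_\Pi\zeta=\mathcal L\zeta$. So $\mathcal F(X)+\mathcal F'(X)\dot X$ is a bilinear differential expression in $\mathcal F(X)$ and $\dot X$. If $s_1$ is large enough, we obtain

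$$\|\mathcal F(X)\|_s+\|\dot X\|_s\lesssim1+\|X\|_{s+s_1},\qquad \|\dot X\|_0\lesssim\|\mathcal F(X)\|_{s_1}. \tag{6.1}$$

By Taylor's formula, for $\|X'\|_{s_1}\le1$,

$$\|\mathcal F(X+X')\|_0\lesssim\|\mathcal F(X)\|_{s_1}\|\dot X\|_{s_1}+\|X'-\dot X\|_{s_1}+\|X'\|_{s_1}^2. \tag{6.2}$$

All constants are independent of $\varepsilon_0$.

### Convergence

Let $\mathcal S_\vartheta$ be the standard smoothing operator, followed by subtraction of the bed trace from the vertical component. It preserves the parities and the bed condition. For $b\ge0$,

$$\|\mathcal S_\vartheta\dot X\|_{s+s_1}\lesssim\vartheta^{2s_1}\|\dot X\|_s,\qquad \|\dot X-\mathcal S_\vartheta\dot X\|_s\lesssim\vartheta^{-b}\|\dot X\|_{s+b+s_1}.$$

Set

$$X_0=0,\qquad X_{j+1}=X_j+\mathcal S_{\vartheta_j}\dot X_j,\qquad \vartheta_{j+1}=\vartheta_j^{3/2},\qquad \vartheta_0\ge2 .$$

The correction $\dot X_j$ is defined on a compact parameter set $\mathcal G_j$. Start from $\mathcal G_{-1}=[0,1]\times I'$. If $\sigma>0$, put $\mathcal G_j=\mathcal G_{-1}$. If $\sigma=0$, let $\mathcal G_j$ be the subset of $\mathcal G_{j-1}$ on which

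$$|d_n(X_j)|\ge(1+2^{-j})|n|^{-3}\quad\text{for all }n\in\mathcal R_K. \tag{6.3}$$

We prove by induction that $\|X_j\|_{s_1}\le1$ and $\|\mathcal F(X_j)\|_0\le\vartheta_j^{-10}$. Assume this up to step $j$. By (6.1), for every $s$,

$$1+\|X_j\|_{s+s_1}\le C_s^j\prod_{i<j}\vartheta_i^{2s_1}\lesssim\vartheta_j^{5s_1},$$

with a constant independent of $j$ and $\vartheta_0$. So $\mathcal F(X_j)$ and $\dot X_j$ are $O(\vartheta_j^{5s_1})$ in every norm.

Interpolating with a sufficiently high norm gives $\|\mathcal F(X_j)\|_{s_1}\lesssim\vartheta_j^{-9}$. Then (6.1) and a second interpolation give

$$\|\dot X_j\|_s+\|X_{j+1}-X_j\|_s\lesssim\vartheta_j^{-8}\quad\text{for every }s. \tag{6.4}$$

By (6.2), $\|\mathcal F(X_{j+1})\|_0\le C\vartheta_j^{-16}$. For large $\vartheta_0$ this is at most $\vartheta_{j+1}^{-10}$, and (6.4) gives $\|X_{j+1}\|_{s_1}\le1$. The induction starts once $\varepsilon_0$ is small.

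On $\bigcap_j\mathcal G_j$, the sequence $X_j$ converges in every norm to a smooth zero of $\mathcal F$ that is Lipschitz in the parameters. By §3 and (4.2), this zero gives a solution of (1.1) satisfying (1.3). This proves (a).

### The excluded parameters

Let $\sigma=0$ and fix $\varepsilon$. For $n\in\mathcal R_K$ we have $|\omega^0\cdot n|\lesssim|n|^{1/2}$. So $n/|n|$ is within $O(K^{-1/2})$ of a unit vector perpendicular to $\omega^0$.

The function $\lambda^2(\omega^0\cdot n)^2/|\ell^0(\lambda)\cdot n|$ is comparable to $1$. Its logarithmic derivative is

$$\frac2\lambda-\frac{\partial_\lambda\ell^0(\lambda)\cdot n}{\ell^0(\lambda)\cdot n}.$$

Lemma 3(3) says exactly that this expression is nonzero for $\lambda=1$ and $n\perp\omega^0$. It is therefore bounded away from zero when $I$ is small and $K$ is large.

The remaining contributions to (5.2) have Lipschitz constant $O(\varepsilon_0+K^{-1/2})$. Hence, wherever $X_j$ is defined,

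$$|d_n(X_j)(\lambda)-d_n(X_j)(\lambda')|\ge c|\lambda-\lambda'|,$$

with $c$ independent of $n$, $j$ and $K$. Each inequality in (6.3) thus excludes a set of measure at most $C|n|^{-3}$.

Step $0$ excludes measure at most $C/K$. For $j\ge1$, (6.4) gives $|d_n(X_j)-d_n(X_{j-1})|\lesssim\vartheta_{j-1}^{-8}$. So for large $\vartheta_0$, (6.3) follows from the previous step whenever $|n|\le\vartheta_{j-1}$. Step $j$ therefore excludes measure at most $C/\vartheta_{j-1}$.

The total excluded measure is at most

$$\frac\iota3+\frac CK+C\sum_{j\ge0}\vartheta_j^{-1}.$$

This is less than $\iota$ if we choose $K$, $I'$, $\vartheta_0$ and $\varepsilon_0$ in that order. This proves (b). ∎

## References

1. T. Alazard, G. Métivier, Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves, *Comm. PDE* 34 (2009).
2. I. Bernstein, E. Frieman, M. Kruskal, R. Kulsrud, An energy principle for hydromagnetic stability problems, *Proc. Roy. Soc. A* 244 (1958).
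3. B. Buffoni, E. Wahlén, Steady three-dimensional rotational flows: an approach via two stream functions and Nash–Moser iteration, *Anal. PDE* 12 (2019).
4. A. Craik, S. Leibovich, A rational model for Langmuir circulations, *J. Fluid Mech.* 73 (1976).
5. W. Craig, D. Nicholls, Traveling two and three dimensional capillary gravity water waves, *SIAM J. Math. Anal.* 32 (2000).
6. W. Craig, C. E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, *Comm. Pure Appl. Math.* 46 (1993).
7. J. Gómez-Serrano, L. Liehr, M. A. Taylor, Counterexamples to Grad's conjecture, arXiv:2609.24739.
8. M. Groves, D. Nilsson, S. Pasquali, E. Wahlén, Analytical study of a generalised Dirichlet–Neumann operator and application to three-dimensional water waves on Beltrami flows, arXiv:2307.01702.
9. R. Hamilton, The inverse function theorem of Nash and Moser, *Bull. AMS* 7 (1982).
10. S. Haziot, V. Hur, W. Strauss, J. Toland, E. Wahlén, S. Walsh, M. Wheeler, Traveling water waves: the ebb and flow of two centuries, arXiv:2109.09208.
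11. B. Hilder, G. To, E. Wahlén, Global bifurcation of doubly periodic gravity-capillary waves on Beltrami flows, arXiv:2607.03282.
12. G. Iooss, P. Plotnikov, Small divisor problem in the theory of three-dimensional water gravity waves, *Mem. AMS* 200 (2009).
13. G. Iooss, P. Plotnikov, Asymmetrical three-dimensional travelling gravity waves, *Arch. Ration. Mech. Anal.* 200 (2011).
14. M. Landreman, Analytic toroidal 3D MHD equilibria and steady Euler flows with invariant surfaces, arXiv:2609.26742.
15. S. Leibovich, The form and dynamics of Langmuir circulations, *Annu. Rev. Fluid Mech.* 15 (1983).
16. E. Lokharu, D. S. Seth, E. Wahlén, An existence theory for small-amplitude doubly periodic water waves with vorticity, *Arch. Ration. Mech. Anal.* 238 (2020).
17. J. Reeder, M. Shinbrot, Three-dimensional, nonlinear wave interaction in water of constant depth, *Nonlinear Anal.* 5 (1981).
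18. D. S. Seth, K. Varholm, E. Wahlén, Symmetric doubly periodic gravity-capillary waves with small vorticity, arXiv:2204.13093.
19. D. S. Seth, K. Varholm, E. Wahlén, J. Weber, Rigidity of symmetric doubly-periodic water waves near shear flows, arXiv:2504.20221.
20. E. Wahlén, Non-existence of three-dimensional travelling water waves with constant non-zero vorticity, *J. Fluid Mech.* 746 (2014).
21. H. Weitzner, Ideal magnetohydrodynamic equilibrium in a non-symmetric topological torus, *Phys. Plasmas* 21 (2014).
22. E. Zehnder, Generalized implicit function theorems with applications to some small divisor problems I, *Comm. Pure Appl. Math.* 28 (1975).
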